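\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\TT}{\mathcal T}
\title{Why the Bayes-Optimal Bandit Policy Stops Exploring on Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent The policy that maximizes expected total reward in a Bayesian bandit with horizon $n$ is also asymptotically efficient at every fixed parameter: it attains the Lai--Robbins bound. We prove this for any number of independent arms, in a class that includes Bernoulli rewards with Beta priors and normal rewards with normal priors. When the best arm is unique, we determine the regret up to a bounded term. An inferior arm at Kullback--Leibler divergence $D$ from the best is pulled $(\log n-\frac32\log\log n)/D+O(1)$ times on average, and only the bounded term depends on the prior. The proof does not solve the dynamic program. An arm yields evidence only when pulled, and it is pulled only while the evidence against it lies below a threshold. That threshold caps what can be learned about the arm, and hence the cost of learning it. The same upper bound holds for the finite-horizon Gittins index policy.
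\end{abstract}

\section{Introduction}

A decision maker who has $n$ periods and a prior over several unknown options can compute the best way to try them by backward induction. Her policy is best on average over the prior. Learning rules, however, are usually judged by what they lose in the one environment they actually face. By that standard, Lai and Robbins (1985) showed that a uniformly good rule must try an inferior option about $\log n/D$ times or more, where $D$ is its divergence from the best option. Several heuristics inspired by the Bayesian problem attain this bound. Does the exact solution of that problem attain it too?

The question does not reduce to a comparison of averages. The optimal Bayes regret is typically of order $(\log n)^2$ and comes from environments in which two arms are nearly tied (Lai, 1987). A policy could waste a large multiple of $\log n$ pulls in every other environment without affecting this leading term. Nor is there an index to analyze, since the Gittins theorem does not apply to a finite undiscounted horizon. Previous work has therefore studied the case of one unknown arm, or substitutes for the optimal policy. To our knowledge, the question has been open even for two Bernoulli arms with uniform priors.

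We answer it affirmatively and find the next term as well. At every parameter, every Bayes-optimal policy pulls an inferior arm at most
\[
\frac{\log n-\frac32\log\log n}{D}+O(1)
\]
times in expectation. When the best arm is unique, this is an equality.

The argument builds on an idea of Zhang (2026). In that paper, two partners receive feedback only from a joint activity, which takes place only while a belief is below a participation threshold. Since one report has a limited effect, the threshold imposes a ceiling on beliefs. There the ceiling explains a loss, because the activity ends while it is still valuable. Here it yields a guarantee. We derive a participation constraint for pulling an arm and show that it puts a ceiling on the log-likelihood ratio against that arm. Evidence accrues at rate $D$ per pull, so a ceiling on evidence is a bound on pulls.

Two difficulties have no counterpart in that model. First, the threshold depends on the best arm, which is itself unknown. We must show that the policy learns enough about the best arm \emph{before} it overspends on an inferior one. We do so by bringing forward pulls that the policy is almost certain to make anyway, which buys the missing information at almost no cost. Second, bad luck may lead the policy to drop the best arm, after which no evidence about that arm arrives. We show that such interruptions add a vanishing amount to expected regret.

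Section~\ref{sec:lit} discusses earlier work and Section~\ref{sec:model} states the result. Sections~\ref{sec:ceiling} and~\ref{sec:after} prove the upper bound, and Section~\ref{sec:stop} the lower bound. Sections~\ref{sec:scope} and~\ref{sec:end} treat the scope of the result and conclude.

\section{Related literature}\label{sec:lit}

The finite-horizon Bayesian bandit goes back to Bradt, Johnson and Karlin (1956); see Berry and Fristedt (1985). With one unknown arm it is a stopping problem, analyzed asymptotically by Chernoff and Ray (1965) and Burnetas and Katehakis (2003). Lai (1987) uses the one-armed boundary to construct confidence-bound rules that are efficient to first order in both the Bayesian and the frequentist sense. That boundary, evaluated at a sample size of order $\log n$, already suggests our coefficient $3/2$. Here all arms are unknown and the policy is the exact optimum.

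The Lai--Robbins bound is attained by Thompson sampling (Kaufmann, Korda and Munos, 2012; Agrawal and Goyal, 2013) and by Bayes-UCB (Kaufmann, 2018). Closest to our question are studies of the finite-horizon Gittins index, a tractable substitute for the optimal policy. Lattimore (2016) proves logarithmic regret for it with normal rewards, and Kaufmann (2018) proves the efficiency of confidence-bound rules that approximate it. Proposition~\ref{prop:index} gives the Lai--Robbins constant for the index policy itself. Negative terms of order $\log\log n$ appear in bounds for other rules (Honda and Takemura, 2015) and in lower bounds (Garivier, M\'enard and Stoltz, 2019). Bayesian optimality alone guarantees little at a fixed parameter: in best-arm identification, the Bayes-optimal policy can fail to achieve exponentially small error (Komiyama, 2022).

That optimal experimentation can abandon the best option is due to Rothschild (1974). Our use of the reciprocal of a posterior probability to measure the resulting delay follows Agrawal and Goyal (2013). Reordering pulls is the classical device behind index theorems (Gittins, 1979); we use an approximate version and estimate its error. For discounted indices, the preprint \emph{Off-Path Experimentation and Equilibrium Selection} (2026) studies the duration of experimentation and uses a cumulative-loss stopping rule like the one in Appendix~\ref{app:floor}. The ceiling argument comes from Zhang (2026, Proposition~4.2), and our imitation with fictitious data parallels Appendix~B.2 of that paper.

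\section{Optimal experimentation and its regret}\label{sec:model}

\subsection{Arms, priors and policies}

There are $K\ge2$ arms and $n$ periods, with one pull per period. An arm with parameter $u\in\mathbb R$ gives independent rewards with law $e^{ux-\psi(u)}\nu(dx)$, where $\nu$ is a nondegenerate probability measure. Its mean is $\mu(u)=\psi'(u)$. The Kullback--Leibler divergence between parameters is
\[
D(u,v)=\psi(v)-\psi(u)-\mu(u)(v-u).
\]
Under the prior, the parameters $\xi_1,\dots,\xi_K$ are independent with densities $f_1,\dots,f_K$. Write $M_j=\mu(\xi_j)$ and $\overline M=\max_j|M_j|$.

\begin{assumption}[Rewards and priors]\label{ass}
The function $\psi$ is finite on $\mathbb R$ with $\psi''\le1$. For some $B\ge1$ and all $j$ and $u$,
\[
B^{-1}e^{-Bu^2}\le f_j(u)\le Be^{-|u|/B}.
\]
\end{assumption}

Any bound on the variance can be rescaled to one. The assumption thus admits normal rewards with a known common variance and every such family with bounded rewards. It admits all normal priors and, for Bernoulli rewards, all Beta priors on the success probabilities. Priors may differ across arms.

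A \emph{Bayes policy} $\pi$ for horizon $n$ maximizes expected total reward under the prior. It is a mixture of deterministic Bayes policies, and our bounds are uniform over these, so we take $\pi$ to be deterministic. Its continuation is optimal after almost every history it reaches. Null sets of histories are the same under the prior and under every fixed parameter, and we ignore them.

We evaluate $\pi$ at a fixed vector $\theta$, labeled so that $\theta_1=\max_j\theta_j$. Arm $j$ is \emph{best} if $\theta_j=\theta_1$ and \emph{inferior} otherwise. Let $N_j$ be its total number of pulls, and put
\[
\mu_j=\mu(\theta_j),\qquad \Delta_j=\mu_1-\mu_j,\qquad D_j=D(\theta_j,\theta_1).
\]
Regret is $R_n(\theta)=\sum_j\Delta_j\E_\theta N_j$. Throughout,
\[
L=\log n,\qquad b=L-\tfrac32\log L.
\]
Positive constants $c$ and $C$ depend only on $\theta$, $\nu$, $K$ and $B$ and may change from line to line; numbered constants are fixed. All statements are for sufficiently large $n$, depending on the same quantities.

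\subsection{What the Bayes policy achieves}

\begin{proposition}[The regret of the Bayes policy]\label{prop:main}
Suppose Assumption~\ref{ass} holds. Fix any $\theta\in\mathbb R^K$, an inferior arm $i$, and any Bayes policy for each horizon $n$.
\begin{enumerate}
\item[(i)] $\E_\theta N_i\le b/D_i+C$, and $\E_\theta N_i/\log n\to1/D_i$.
\item[(ii)] If the best arm is unique, then also $\E_\theta N_i\ge b/D_i-C$. Hence
\[
R_n(\theta)=\Bigl(\sum_{i\ne1}\frac{\Delta_i}{D_i}\Bigr)\Bigl(\log n-\frac32\log\log n\Bigr)+O(1).
\]
\end{enumerate}
\end{proposition}

\subsection{Imitation and the participation constraint}

Think of each arm as holding a stack of rewards, read in order. At a history $h$, let $s_j$ be the number of entries read from arm $j$, called its \emph{count}, and let $N_j'=N_j-s_j$ be its number of remaining pulls. Under the posterior law $\PP_h$, the parameters are independent and the unread entries are drawn given the parameters. The true conditional law is $\PP_\theta(\cdot\mid h)$.

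A \emph{trial} at $h$ is a sequential procedure that makes a bounded number of draws and then passes or fails. An \emph{advance} draw reads the next entry of a stack, which $\pi$ may later request. A \emph{spare} draw is an extra reward, independent of the stacks given the parameters. Run the trial and $\pi$ separately on the same stacks. Let $V$ be the event that the trial passes, and let $U$ be the number of its draws that $\pi$ never reads, including all spare draws.

\begin{lemma}[Imitation]\label{lem:imit}
Let $I$ be a set of arms and $j\notin I$. Every trial that makes no draw from $I$ satisfies
\begin{equation}\label{eq:imit}
\E_h\Bigl[\one_V\sum_{i\in I}(M_j-M_i)N_i'\Bigr]\le2\,\E_h[U\overline M].
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ periods remain, and consider the following imitator. It first conducts the trial. If the trial passes, it draws for each $i\in I$ a fictitious parameter from that arm's posterior, and a fictitious stack given this parameter. It then simulates $m$ steps of $\pi$. When $\pi$ requests an entry read in advance, the imitator supplies it without pulling. When the trial has passed and $\pi$ requests an arm in $I$, it supplies a fictitious entry, pulls $j$ instead and ignores the outcome. Otherwise it pulls the requested arm.

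The trial is independent of the real and the fictitious arms in $I$. The parameters and stacks facing the simulated policy therefore have, jointly with the trial, the law $\PP_h$. Interpret $M_k$, $N_k'$ and $U$ in this simulated system. The imitator makes $m+U$ real pulls, each with mean at most $\overline M$ in absolute value. Apart from the $U$ unused draws, their means sum to
\[
\sum_kM_kN_k'+\one_V\sum_{i\in I}(M_j-M_i)N_i'.
\]
Stopping after $m$ real pulls gives an admissible policy whose sum of means is at least this expression minus $2U\overline M$. The optimal continuation value is $\E_h\sum_kM_kN_k'$, so \eqref{eq:imit} follows.
\end{proof}

Take the empty trial, which always passes. If $\pi$ pulls $i$ at $h$, then $1\le N_i'\le n$, and the lemma gives the participation constraint
\[
\E_h(M_j-M_i)^+\le n\,\E_h(M_i-M_j)^+\qquad\text{for every }j\ne i.
\]
An arm is pulled only if its possible advantage, enjoyed over the whole horizon, covers its expected shortfall today.

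\section{How far experience can go}\label{sec:ceiling}

\subsection{Evidence and typical data}

Let $W_j(s)$ be the sum of the first $s$ rewards of arm $j$, minus $s\mu_j$. Define the log-likelihood relative to the truth, its integral, and the posterior by
\begin{gather*}
\ell_{j,s}(u)=(u-\theta_j)W_j(s)-sD(\theta_j,u),\\
Q_{j,s}=\int e^{\ell_{j,s}(u)}f_j(u)\,du,\qquad
\Pi_{j,s}(du)=Q_{j,s}^{-1}e^{\ell_{j,s}(u)}f_j(u)\,du.
\end{gather*}
The function $\ell_{j,s}$ is concave, with derivative $W_j(s)-s(\mu(u)-\mu_j)$. The \emph{evidence against} an inferior arm $i$ is $Z_i(s)=-\ell_{i,s}(\theta_1)$. Under $\PP_\theta$ it is a random walk with drift $D_i$.

For $y\ge1$, call arm $j$ \emph{$y$-typical at $s$} if
\[
|W_j(s)|\le\sqrt{ys}\qquad\text{and}\qquad\int e^{\ell_{j,s}(u)+|u|/(2B)}f_j(u)\,du\le e^y.
\]
Let $\TT_y$ be the event that every arm is $y$-typical at every $s\le n$. We use the scales
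\[
y_0=L^{1/10},\qquad t=\lceil L^4\rceil,\qquad r_s=L^{2/5}/\sqrt{s+1}.
\]

\begin{lemma}[Posterior estimates]\label{lem:post}
There is a constant $C_0$ such that the following hold for every arm $j$, $0\le s\le n$ and $y\ge1$.
\begin{enumerate}
\item[(i)] $Q_{j,s}\ge c/\sqrt{s+1}$.
\item[(ii)] If $|W_j(s)|\le\sqrt{ys}$ and $s\ge C_0y$, then $Q_{j,s}\le Ce^{Cy}/\sqrt s$ and, for $r\ge\sqrt{C_0y/s}$,
\[
\int_{|u-\theta_j|\ge r}\bigl(1+\mu(u)^2\bigr)\,\Pi_{j,s}(du)\le Ce^{-cs\min(r,r^2)}.
\]
\item[(iii)] If $j$ is $16L$-typical at $s$, then $\int\mu^2\,d\Pi_{j,s}\le CL^2$.
\item[(iv)] If $j$ is $4y_0$-typical at $s$, then $\Pi_{j,s}\{|u-\theta_j|\ge r_s\}\le e^{-L^{3/10}}$.
\item[(v)] Let $j$ be $4y_0$-typical at $s$. If $s<L^{9/10}$, or if $j$ is best and $s<t$, then $\Pi_{j,s}\{u\ge\theta_1+2r_s\}\ge e^{-CL^{9/10}}$.
\item[(vi)] $\PP_\theta(\TT_y^c)\le CLe^{-y/4}$.
\end{enumerate}
\end{lemma}

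Appendix~\ref{app:post} gives the proof.

\subsection{The ceiling on evidence}

The participation constraint is sharp only when some best arm is already well known. If none is, the next lemma supplies the missing information. Its trial reads entries that any policy with small Bayes regret must eventually read, so hardly any draw is wasted. The trial is tailored to $\theta$. This is legitimate because $\pi$ must do at least as well as every policy.

\begin{lemma}[An almost free trial]\label{lem:free}
Suppose that at $h$ every count is below $t$, every arm is $y_0$-typical at its count, and an inferior arm $i$ has $s_i\ge L^{9/10}$. There is a trial that makes no draw from $i$, passes only if arm~1 reaches count $t$ and is $4y_0$-typical there, and satisfies
\[
\PP_h(V)\ge e^{-CL^{1/10}},\qquad \E_h[U\overline M]\le e^{-L^{3/10}/3}.
\]
\end{lemma}

Appendix~\ref{app:free} gives the proof. Write $\tau_i(x)=\min\{s:Z_i(s)>x\}$.

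\begin{proposition}[The ceiling]\label{prop:ceiling}
There are constants $A$ and $C_1$ such that, on $\TT_{y_0}$, every inferior arm satisfies $N_i\le\tau_i(b+A)\le C_1L$.
\end{proposition}

\begin{proof}
On $\TT_{y_0}$ we have $|Z_i(s)-sD_i|\le C\sqrt{y_0s}$. For any fixed $A$ and large $n$, therefore, $L/(2D_i)\le\tau_i(b+A)\le2L/D_i$. Suppose the claim fails, and let $h$ be the first history at which $\pi$ pulls an inferior arm $i$ with $s_i=\tau_i(b+A)$.

\emph{The value of arm $i$.} Put $v=\theta_1-1/L$, $\lambda=\mu(v)$ and $\ell=\ell_{i,s_i}$. On $[v,\theta_1]$ we have $-CL\le\ell'\le-cL$. By concavity, $\ell(v+x)\le-b-A+C-cLx$ for $x\ge0$. Lemma~\ref{lem:post}(i) and $\mu'\le1$ give
\begin{equation}\label{eq:option}
\E_h(M_i-\lambda)^+\le C\sqrt L\,e^{-b-A}\int_0^\infty xe^{-cLx}\,dx\le\frac{Ce^{-A}}n,
\end{equation}
with $C$ independent of $A$. By Lemma~\ref{lem:post}(ii), $\E_h(\lambda-M_i)^+\ge\Delta_i/2$. Define
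\[
g_i=(\lambda-M_i)^+-n(M_i-\lambda)^+,
\]
and fix $A$ large enough that these bounds give $\E_hg_i\ge\Delta_i/4$ for each inferior $i$.

\emph{Replacing it.} Since $1\le N_i'\le n$, we have $(M_j-M_i)N_i'\ge g_i-n(\lambda-M_j)^+$. Consider a trial that avoids $i$ and passes only if a given best arm $j$ is $4y_0$-typical at a count of at least $t$. After a pass, the posterior mean of $(\lambda-M_j)^+$ is at most $Ce^{-cL^2}$, by Lemma~\ref{lem:post}(ii) with $r=1/L$. Also $V$ is independent of $M_i$. Lemma~\ref{lem:imit} thus yields
\begin{equation}\label{eq:contr}
\frac{\Delta_i}8\,\PP_h(V)\le2\,\E_h[U\overline M].
\end{equation}
If some best arm already has count at least $t$, the empty trial contradicts \eqref{eq:contr}. Otherwise all counts are below $t$, because $h$ is the first violation. The trial of Lemma~\ref{lem:free} then contradicts \eqref{eq:contr}.
\end{proof}

The coefficient $3/2$ arises in \eqref{eq:option}. Normalizing the posterior contributes $L^{1/2}$. The relevant alternatives occupy a width of order $1/L$, and they beat arm~1 by an amount of order $1/L$.

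The last pull takes the evidence only a bounded distance past the threshold, on average. For a random walk whose increment $Y$ has positive mean, the expected excess over any level $x\ge0$ is at most $\E(Y^+)^2/\E Y$ (Lorden, 1970). With Wald's identity, this gives
\begin{equation}\label{eq:wald}
x\le D_i\,\E_\theta\tau_i(x)\le x+C.
\end{equation}

\section{After the best arm is dropped}\label{sec:after}

The ceiling holds on typical data. Atypical data are much more likely than $1/n$ and may cost order $n$, so they need a separate argument. The danger is that arm~1 looks poor and is set aside, which freezes its posterior. Fix $\eta>0$ with $\theta_i\le\theta_1-4\eta$ for every inferior $i$, and let
\[
p_s=\Pi_{1,s}\{u\ge\theta_1-\eta\},\qquad p=\min_{s\le n}p_s.
\]

\begin{lemma}[How long neglect lasts]\label{lem:delay}
With $\PP_\theta$-probability at least $1-n^{-2}$, inferior arms receive at most $CL^6/p$ pulls in total.
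\end{lemma}

\begin{lemma}[How low the belief falls]\label{lem:low}
For $z\ge0$, $\PP_\theta(p\le e^{-z})\le Ce^{-z-c\sqrt z}$.
\end{lemma}

Appendix~\ref{app:after} proves both. The first holds because retesting arm~1 is cheap, so an optimal policy cannot expect to neglect it for long. The second shows that deep pessimism is rare enough to offset the delay it causes.

\begin{proof}[Proof of Proposition~\ref{prop:main}(i)]
By Lemmas~\ref{lem:post}(vi) and~\ref{lem:low},
\[
\E_\theta\bigl[p^{-1}\one_{\TT_{y_0}^c}\bigr]\le e^{y_0/8}\,\PP_\theta(\TT_{y_0}^c)+\int_{y_0/8}^\infty Ce^{-c\sqrt z}\,dz=o(L^{-6}).
\]
Proposition~\ref{prop:ceiling}, Lemma~\ref{lem:delay} and \eqref{eq:wald} now give
\[
\E_\theta N_i\le\E_\theta\tau_i(b+A)+CL^6\,\E_\theta\bigl[p^{-1}\one_{\TT_{y_0}^c}\bigr]+n^{-1}\le b/D_i+C.
\]

The limit follows by the argument of Lai and Robbins. Obtain $\theta'$ by replacing $\theta_i$ with $\theta_1+\varepsilon$, and let $E=\{N_i\le n/2\}$. The upper bound, applied at $\theta$ and at $\theta'$, gives $\PP_\theta(E)\to1$ and $\PP_{\theta'}(E)=O(L/n)$. By data processing for the divergence between the two laws of the history,
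\[
D(\theta_i,\theta_1+\varepsilon)\,\E_\theta N_i\ge\PP_\theta(E)\log\frac1{\PP_{\theta'}(E)}-\log2\ge(1-o(1))L.
\]
Let $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\section{Where learning stops}\label{sec:stop}

The ceiling leaves open whether the policy stops well short of it. Halfway through the horizon, however, an inferior arm can be retested at bounded expected cost. If the policy often ended with too little evidence against that arm, the retest would pay.

\begin{proposition}[Evidence reaches the ceiling]\label{prop:floor}
Suppose the best arm is unique. For every inferior $i$ and $z\ge0$,
\[
\PP_\theta\bigl(Z_i(N_i)\le b-z\bigr)\le Ce^{-cz}+CLe^{-y_0/4}.
\]
\end{proposition}

Appendix~\ref{app:floor} gives the proof.

\begin{proof}[Proof of Proposition~\ref{prop:main}(ii)]
The process $e^{-Z_i(s)}$ is a martingale with mean one, so $\PP_\theta(\inf_sZ_i(s)\le-x)\le e^{-x}$. Integrate Proposition~\ref{prop:floor} over $z\in[0,b]$, and use this bound for $z>b$. The result is $\E_\theta(b-Z_i(N_i))^+\le C$. The count $N_i$ is a bounded stopping time for arm $i$ given the other stacks. Wald's identity therefore gives $D_i\E_\theta N_i=\E_\theta Z_i(N_i)\ge b-C$.
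\end{proof}

The number of pulls of each inferior arm thus behaves like the duration of a separate one-sided likelihood-ratio test.

\begin{corollary}[Fluctuations]
Suppose the best arm is unique. Under $\PP_\theta$, the variables $(N_i-L/D_i)/\sqrt L$, $i\ne1$, converge jointly in law to independent centered normal variables with variances $(\theta_1-\theta_i)^2\psi''(\theta_i)/D_i^3$.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:ceiling} and~\ref{prop:floor}, $\tau_i(b-\log L)\le N_i\le\tau_i(b+A)$ with probability tending to one. By \eqref{eq:wald}, the two bounds differ by $O(\log L)$ in expectation. Passage times of different arms are independent. For increments with mean $D>0$ and variance $\sigma^2<\infty$, $(\tau(x)-x/D)/\sqrt x$ converges in law to $\mathcal N(0,\sigma^2/D^3)$ (Gut, 2009, Chapter~3).
\end{proof}

\section{Robustness and scope}\label{sec:scope}

The ceiling also applies to the usual substitute for the Bayes policy. With $m$ periods left, the \emph{finite-horizon Gittins index} of arm $j$ is
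\[
\Lambda_j=\sup_{1\le\sigma\le m}\frac{\E_h[M_j\sigma]}{\E_h\sigma},
\]
where $\sigma$ ranges over stopping times of that arm's future rewards. The index policy pulls an arm with the largest index.

\begin{proposition}[The index policy]\label{prop:index}
Under Assumption~\ref{ass}, Proposition~\ref{prop:main}(i) also holds for the finite-horizon Gittins index policy.
\end{proposition}

Appendix~\ref{app:index} gives the proof.

The results have four limits. Imitation uses the independence of the priors, so correlated priors are not covered. Nor are families with unbounded variance, such as the Poisson family. When several arms tie for best, we prove the second-order upper bound and the first-order limit, but not the second-order lower bound. Finally, the constants are not uniform in $\theta$, and the proofs give no useful numerical bound at moderate horizons.

\section{Conclusion}\label{sec:end}

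The exact Bayesian solution of the bandit problem needs no correction to be asymptotically efficient at a fixed parameter. It samples an inferior arm only while the evidence against the arm is below a threshold, and it samples nearly up to that threshold. The level is $\log n-\frac32\log\log n$ up to a bounded term, whatever the prior in our class. Dividing it by the rate at which evidence accrues gives the expected number of pulls, and hence the regret.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Agrawal, S. and Goyal, N. (2013). Further optimal regret bounds for Thompson sampling. \emph{AISTATS}.

Berry, D. A. and Fristedt, B. (1985). \emph{Bandit Problems}. Chapman and Hall.

Bradt, R. N., Johnson, S. M. and Karlin, S. (1956). On sequential designs for maximizing the sum of $n$ observations. \emph{Annals of Mathematical Statistics}, 27.

Burnetas, A. N. and Katehakis, M. N. (2003). Asymptotic Bayes analysis for the finite-horizon one-armed-bandit problem. \emph{Probability in the Engineering and Informational Sciences}, 17.

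Chernoff, H. and Ray, S. N. (1965). A Bayes sequential sampling inspection plan. \emph{Annals of Mathematical Statistics}, 36.

Garivier, A., M\'enard, P. and Stoltz, G. (2019). Explore first, exploit next: The true shape of regret in bandit problems. \emph{Mathematics of Operations Research}, 44.

Gittins, J. C. (1979). Bandit processes and dynamic allocation indices. \emph{Journal of the Royal Statistical Society B}, 41.

Gut, A. (2009). \emph{Stopped Random Walks}, 2nd edition. Springer.

Honda, J. and Takemura, A. (2015). Non-asymptotic analysis of a new bandit algorithm for semi-bounded rewards. \emph{Journal of Machine Learning Research}, 16.

Kaufmann, E. (2018). On Bayesian index policies for sequential resource allocation. \emph{Annals of Statistics}, 46.

Kaufmann, E., Korda, N. and Munos, R. (2012). Thompson sampling: An asymptotically optimal finite-time analysis. \emph{ALT}.

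Komiyama, J. (2022). Suboptimal performance of the Bayes optimal algorithm in frequentist best arm identification. Preprint.

Lai, T. L. (1987). Adaptive treatment allocation and the multi-armed bandit problem. \emph{Annals of Statistics}, 15.

Lai, T. L. and Robbins, H. (1985). Asymptotically efficient adaptive allocation rules. \emph{Advances in Applied Mathematics}, 6.

Lattimore, T. (2016). Regret analysis of the finite-horizon Gittins index strategy for multi-armed bandits. \emph{COLT}.

Lorden, G. (1970). On excess over the boundary. \emph{Annals of Mathematical Statistics}, 41.

\emph{Off-Path Experimentation and Equilibrium Selection} (2026). arXiv:2612.39646.

Rothschild, M. (1974). A two-armed bandit theory of market pricing. \emph{Journal of Economic Theory}, 9.

Zhang, W. (2026). Why good experience can end joint activity. arXiv:2611.02292.
\par}

\appendix

\section{Posterior estimates}\label{app:post}

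We use Ville's inequality: a nonnegative supermartingale with initial value $a$ ever reaches $x$ with probability at most $a/x$. Under $\PP_\theta$, the integral of $e^{\ell_{j,s}}$ against any fixed finite measure is a martingale in $s$.

Since $\psi''\le1$, a centered reward $Y$ satisfies $\E e^{aY}\le e^{a^2/2}$ at every parameter. Hence a centered sum of $s$ rewards exceeds $x>0$ with probability at most $e^{-x^2/(2s)}$, and the same bound holds for its running maximum and for its negative. In particular, for each $k\ge0$,
\begin{equation}\label{eq:dyadic}
\PP_\theta\bigl(|W_j(s)|>\sqrt{ys}\text{ for some }s\in[2^k,2^{k+1})\bigr)\le2e^{-y/4}.
\end{equation}

We also have $|\mu(u)|\le C+|u|$. By strict convexity and $\psi''\le1$, there is $c_0>0$ with
\[
c_0\min(r,r^2)\le D(\theta_j,u)\le r^2/2,\qquad r=|u-\theta_j|.
\]
Finally,
\begin{equation}\label{eq:var}
\psi''(u)=\frac12\iint(x-x')^2e^{u(x+x')-2\psi(u)}\nu(dx)\nu(dx')\ge ce^{-Cu^2}.
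\end{equation}
To see the inequality, restrict the integral to a bounded square on which it is positive, and use $\psi(u)\le\mu(0)u+u^2/2$.

\begin{proof}[Proof of Lemma~\ref{lem:post}]
(i) Integrate over an interval of length $1/\sqrt{s+1}$ adjacent to $\theta_j$, on the side where $(u-\theta_j)W_j(s)\ge0$. There $\ell_{j,s}\ge-1/2$ and $f_j\ge c$.

(ii) Take $C_0=4/c_0^2$. For $x=|u-\theta_j|\ge\sqrt{C_0y/s}$,
\[
\ell_{j,s}(u)\le x\sqrt{ys}-c_0s\min(x,x^2)\le-\tfrac12c_0s\min(x,x^2).
\]
The function $(1+\mu^2)f_j$ is bounded. The integral of $(1+\mu^2)e^{\ell_{j,s}}f_j$ over $x\ge r$ is therefore at most $Cs^{-1/2}e^{-c_0s\min(r,r^2)/4}$. Dividing by (i) gives the tail bound. On the remaining interval, of length $2\sqrt{C_0y/s}$, we have $\ell_{j,s}\le\sqrt{C_0}\,y$. This gives the bound on $Q_{j,s}$.

(iii) For a $y$-typical arm, (i) and Markov's inequality give
\begin{equation}\label{eq:exptail}
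\Pi_{j,s}\{|u|\ge x\}\le C\sqrt{s+1}\,e^{y-x/(2B)}.
\end{equation}
With $y=16L$ and $s\le n$, the second moment of $u$ is at most $CL^2$.

(iv) If $s\ge4C_0y_0$, apply (ii) and note that $s\min(r_s,r_s^2)\ge L^{2/5}/2$. Otherwise $r_s\ge cL^{7/20}$, and \eqref{eq:exptail} applies.

(v) For $u\in[\theta_1+2r_s,\theta_1+3r_s]$, either hypothesis gives $s(u-\theta_j)^2\le CL^{9/10}$. Hence $\ell_{j,s}(u)\ge-CL^{9/10}$. Also $f_j(u)\ge e^{-CL^{4/5}}$, the interval has length at least $L^{-2}$, and $Q_{j,s}\le e^{4y_0}$.

(vi) Sum \eqref{eq:dyadic} over $O(L)$ dyadic ranges. Apply Ville's inequality to the second condition of typicality.
\end{proof}

\section{The almost free trial}\label{app:free}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Give each best arm the target count $t$, and each inferior arm the target $\lceil L^{9/10}\rceil$. Among arms below target, repeatedly choose one with the smallest count and make an advance draw. Fail as soon as an arm is not $4y_0$-typical at its new count. Pass if all targets are reached without failure. Arm $i$ is never drawn.

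\emph{The probability of passing.} Under $\PP_\theta(\cdot\mid h)$, apply \eqref{eq:dyadic} to the new increments, and Ville's inequality to the martingale in the definition of typicality. With probability at least $1/2$, for all arms $k$ and all $s_k\le s\le t$, we have $|W_k(s)-W_k(s_k)|\le\sqrt{y_0(s-s_k)}$ and the martingale stays below $e^{4y_0}$. The trial then passes.

On the first $t$ entries of the stacks, the density of $\PP_h$ with respect to $\PP_\theta(\cdot\mid h)$ is
\[
\prod_k\frac{Q_{k,t}}{Q_{k,s_k}}\ge\Bigl(\frac{ce^{-y_0}}{\sqrt{t+1}}\Bigr)^K.
\]
Hence $\PP_h(V)\ge e^{-Cy_0}$.

\emph{A bound on Bayes regret.} The policy $\pi$ minimizes $\E_h\sum_k(\max_lM_l-M_k)N_k'$. An alternative is to pull each arm $\lceil n^{2/3}\rceil$ times and then keep the arm with the highest average among these draws. Each average has mean absolute error at most $n^{-1/3}$, and $\E_h\overline M\le CL$ by Lemma~\ref{lem:post}(iii). Therefore
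\begin{equation}\label{eq:etc}
\E_h\sum_k\bigl(\max_lM_l-M_k\bigr)N_k'\le CLn^{2/3}.
\end{equation}

\emph{Wasted draws.} Let $E_{k,s}$ be the event that the trial reads entry $s+1$ of arm $k$ and $\pi$ ends with $N_k=s$. If $U>0$, some $E_{k,s}$ with $s_k\le s<t$ occurs. Fix such $k$ and $s$, and let
\[
G=\{\xi_l\le\theta_1+r_s\text{ for all }l\ne k\}.
\]
When the trial is about to read this entry, every arm is $4y_0$-typical at its current count. That count is at least $s$, unless the arm is inferior and has count at least $L^{9/10}$. In the latter case the radius in Lemma~\ref{lem:post}(iv) is at most $L^{-1/20}$, which is less than the arm's distance from $\theta_1$. Applying that lemma to the posterior given the trial's data so far,
\[
\PP_h(E_{k,s}\setminus G)\le Ke^{-L^{3/10}}.
\]

The event $E_{k,s}\cap G$ is determined by the first $s$ entries of arm $k$ and the parameters and stacks of the other arms. Given these variables, $\xi_k$ has law $\Pi_{k,s}$. Lemma~\ref{lem:post}(v) gives
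\[
\PP_h\bigl(E_{k,s}\cap G\cap\{\xi_k\ge\theta_1+2r_s\}\bigr)\ge e^{-CL^{9/10}}\,\PP_h(E_{k,s}\cap G).
\]
On the event on the left, $\pi$ makes at least $n/2$ further pulls of other arms. By \eqref{eq:var}, each loses at least $\mu(\theta_1+2r_s)-\mu(\theta_1+r_s)\ge e^{-CL^{4/5}}$. Comparison with \eqref{eq:etc} gives $\PP_h(E_{k,s}\cap G)\le n^{-1/4}$.

Summing over $k$ and $s$ yields $\PP_h(U>0)\le CL^4e^{-L^{3/10}}$. Since $U\le Kt$ and $\E_h\overline M^2\le CL^2$, Cauchy--Schwarz gives $\E_h[U\overline M]\le CL^7e^{-L^{3/10}/2}\le e^{-L^{3/10}/3}$.
\end{proof}

\section{Proofs for neglect of the best arm}\label{app:after}

\subsection{How long neglect lasts}

Optimality restricts the policy under the posterior, whereas we need a bound under $\theta$. We divide play into blocks so short that the two laws nearly agree.

\begin{proof}[Proof of Lemma~\ref{lem:delay}]
A block starting at $h$ has quotas $k_j=\lfloor s_j/L^2\rfloor$ and size $x=\lceil L^3/p_{s_1}\rceil$. It ends at the first of three events:
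\begin{itemize}
\item some arm $j$ receives its $(k_j+1)$th pull within the block (a \emph{growth} block);
\item inferior arms have received $x$ pulls within the block, with no quota exceeded (a \emph{full} block);
\item the horizon is reached.
\end{itemize}
The next block starts immediately. Let $F$ be the event that the block is full. We claim that $\PP_\theta(F\mid h)\le1/2$ whenever every arm is $16L$-typical at its count.

\emph{A retest of arm 1.} Let $I$ consist of the inferior arms with $s_i\ge L^2$. Other inferior arms have quota zero, so $\sum_{i\in I}N_i'\ge x$ on $F$. The trial takes $\lceil C_2L\rceil$ spare draws from arm~1 and passes if their average is at least $\mu(\theta_1-2\eta)$. For a large constant $C_2$,
\begin{equation}\label{eq:retest}
\PP_h(V\mid\xi)\ge\tfrac12\ \text{ if }\xi_1\ge\theta_1-\eta,\qquad
\PP_h(V\mid\xi)\le n^{-4}\ \text{ if }\xi_1\le\theta_1-3\eta.
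\end{equation}
For $i\in I$, Lemma~\ref{lem:post}(ii) gives $\PP_h(\xi_i>\theta_1-3\eta)\le Ce^{-cL^2}$. Thus $\PP_h(V,\,M_1<M_i)\le2n^{-4}$. By Cauchy--Schwarz and Lemma~\ref{lem:post}(iii), the negative terms on the left of \eqref{eq:imit}, with $j=1$, have total expectation at most one in absolute value. The right side is at most $CL^2$.

Let $H$ be the event that $\xi_1\ge\theta_1-\eta$ and that $|\xi_j-\theta_j|\le\sqrt{16C_0L/s_j}$ for every $j$ with $s_j\ge L^2$. Independence and Lemma~\ref{lem:post}(ii) give $\PP_h(H)\ge p_{s_1}/2$; if $s_1\ge L^2$, the second condition implies the first. On $H$, we have $M_1-M_i\ge c$ for $i\in I$.

The event $F$ depends only on the next $k_j$ entries of each stack $j$. On $H$, the divergence between their laws under $\theta$ and $\xi$ is at most $\sum_jk_j(\xi_j-\theta_j)^2/2\le C/L$. Pinsker's inequality gives $\PP_h(F\mid\xi)\ge\PP_\theta(F\mid h)-C/\sqrt L$. Since $V$ and $F$ are independent given $\xi$, Lemma~\ref{lem:imit} yields
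\[
c\,x\,p_{s_1}\bigl(\PP_\theta(F\mid h)-C/\sqrt L\bigr)\le CL^2.
\]
As $xp_{s_1}\ge L^3$, the claim follows.

\emph{Counting blocks.} A growth block multiplies some $s_j+1$ by at least $1+1/(2L^2)$. There are thus at most $J=\lceil CL^3\rceil$ growth blocks. If $\TT_{16L}$ holds and there are more than $4J$ blocks, at least $3J$ of the first $4J$ start from typical data and are full. By the claim and the Azuma--Hoeffding inequality, this has probability at most $e^{-J/2}$. Also $\PP_\theta(\TT_{16L}^c)\le CLn^{-4}$. Every block contains at most $\lceil L^3/p\rceil$ inferior pulls, which proves the lemma.
\end{proof}

\subsection{How low the belief falls}

\begin{proof}[Proof of Lemma~\ref{lem:low}]
It suffices to treat large $z$. Write $v=\theta_1-\eta$, $\ell=\ell_{1,s}$ and $w=-W_1(s)$, and recall that $\ell(\theta_1)=0$. If $\ell(v)<0$, concavity gives $\ell\le\ell(v)$ below $v$ and $\ell\ge\ell(v)$ on $[v,\theta_1]$. In that case $p_s\ge c$.

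Suppose then that $p_s\le e^{-z}$, so that $\ell(v)\ge0$. This says that $sD(\theta_1,v)\le\eta w$; in particular $w\ge0$. For $x\in[\eta/4,\eta/2]$, strict convexity gives
\[
\ell(\theta_1-x)\ge w\Bigl[x-\eta\,\frac{D(\theta_1,\theta_1-x)}{D(\theta_1,v)}\Bigr]\ge cw.
\]
Hence $\int_v^\infty e^\ell f_1\ge ce^{cw}$, and so $\int_{-\infty}^ve^\ell f_1\ge ce^{z+cw}$. Split the last integral at $\theta_1-\sqrt z$. Each part is a nonnegative martingale in $s$, and one of them is at least $ce^{z+cw}$.

The lower part has initial value at most $Ce^{-\sqrt z/B}$. It ever reaches $ce^z$ with probability at most $Ce^{-z-\sqrt z/B}$.

The upper part is at most $e^{w\sqrt z}$. If it is at least $ce^{z+cw}$, then $w\ge\sqrt z/2$, so it has reached $ce^{z+c\sqrt z/2}$. Its initial value is at most one, and Ville's inequality completes the proof.
\end{proof}

\section{Proof that evidence reaches the ceiling}\label{app:floor}

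We prove Proposition~\ref{prop:floor} in three steps. Throughout, $h$ is the history after $\lfloor n/2\rfloor$ periods, and arm~1 is the only best arm.

\emph{Step 1: the halfway history.} Fix $j\ne1$, and obtain $\theta'$ by replacing $\theta_j$ with $\theta_1+1$. For any fixed $c_1>0$, Proposition~\ref{prop:main}(i) at $\theta'$ gives $\PP_{\theta'}(s_j<c_1L)\le CL/n$. On histories with $s_j<c_1L$ and $|W_j(s_j)|\le\sqrt{y_0s_j}$, the density of $\PP_\theta$ with respect to $\PP_{\theta'}$ is
\[
e^{-\ell_{j,s_j}(\theta_1+1)}\le n^{1/4},
\]
provided $c_1$ is small. These histories therefore have $\PP_\theta$-probability at most $n^{-1/2}$.

For $1\le y\le y_0$, call $h$ \emph{$y$-good} if $c_1L\le s_j\le C_1L$ for all $j\ne1$, and $|W_j(s_j)|\le\sqrt{ys_j}$ for all $j$. The count restrictions imply $s_1\ge n/3$, and they confine each count to a bounded number of dyadic ranges. The preceding bound, Proposition~\ref{prop:ceiling} and \eqref{eq:dyadic} give
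\begin{equation}\label{eq:good}
\PP_\theta(h\text{ is not }y\text{-good})\le Ce^{-y/4}+CLe^{-y_0/4}.
\end{equation}

\emph{Step 2: a retest of bounded cost.} Fix a $y$-good $h$ and an inferior arm $i$. By Lemma~\ref{lem:post}(ii),
\[
\E_h\overline M^2\le C,\qquad
\PP_h(M_i>\mu_i+\Delta_i/4)\le Cn^{-c},\qquad
\PP_h(\xi_1>\theta_1+1/L)\le e^{-L^2}.
\]
The trial takes spare draws $X_1,X_2,\dots$ from arm $i$. It fails as soon as
\[
S_k=\sum_{l\le k}\bigl(X_l-\mu_i-\Delta_i/2\bigr)<-\frac{\log4}{\Delta_i}.
\]
If it survives $t$ draws, it passes exactly when their average is at least $\mu(\theta_1+2/L)$.

If $M_i\le\mu_i+\Delta_i/4$, the probability of surviving $k$ draws is at most $Ce^{-ck}$. Hence
\[
\E_h[U\mid\xi]\le C+t\,\one\{M_i>\mu_i+\Delta_i/4\},
\]
and Cauchy--Schwarz gives $\E_h[U\overline M]\le C$.

Let $\mathcal A=[\theta_1+3/L,\theta_1+4/L]$. If $\xi_i\in\mathcal A$, then $e^{-\Delta_iS_k}$ is a supermartingale, so early failure has probability at most $1/4$. The final average falls short with probability at most $e^{-cL^2}$. The trial thus passes with probability at least $1/2$. If instead $\xi_i\le\theta_1+1/L$, it passes with probability at most $e^{-cL^2}$. Consequently $\PP_h(V,\,M_i<M_1)\le Ce^{-cL^2}$.

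Apply Lemma~\ref{lem:imit} with $I=\{1\}$ and $j=i$. The negative part contributes $o(1)$, so
\[
\E_h\bigl[\one_V(M_i-M_1)^+N_1'\bigr]\le C.
\]
Let $F=\{N_j\le C_1L\text{ for all }j\ne1\}$. On $F$ we have $N_1'\ge n/3$. If $\xi_i\in\mathcal A$ and $\xi_1\le\theta_1+1/L$, then $M_i-M_1\ge c/L$. Since $V$ and $F$ are independent given $\xi$,
\begin{equation}\label{eq:miss}
\PP_h(F,\ \xi_i\in\mathcal A)\le CL/n.
\end{equation}

\emph{Step 3: return to the true parameter.} Let
\[
F_z=F\cap\{|W_i(N_i)|\le L,\ Z_i(N_i)\le b-z\}.
\]
This event is determined by the final history. Integrating the likelihood of that history against the posterior gives
\[
\PP_h(F_z,\ \xi_i\in\mathcal A)=\E_\theta\Biggl[\one_{F_z}\,\frac{\int_{\mathcal A}e^{\ell_{i,N_i}}f_i}{Q_{i,s_i}}\prod_{j\ne i}\frac{Q_{j,N_j}}{Q_{j,s_j}}\Biggm|h\Biggr].
\]
On $F_z$, we have $|\ell_{i,N_i}'|\le CL$ on $[\theta_1,\theta_1+4/L]$, so the integral is at least $cL^{-1}e^{z-b}$. Lemma~\ref{lem:post}(ii) gives $Q_{i,s_i}\le Ce^{Cy}/\sqrt L$. Since $N_j\le Cs_j$ on $F$, parts (i) and (ii) of that lemma bound each remaining ratio below by $ce^{-Cy}$. As $e^{-b}=L^{3/2}/n$, the integrand is at least $ce^{z-C_3y}L/n$ on $F_z$, for a constant $C_3$. By \eqref{eq:miss},
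\[
\PP_\theta(F_z\mid h)\le Ce^{C_3y-z}.
\]

On $\TT_{y_0}$, Proposition~\ref{prop:ceiling} ensures both $F$ and $|W_i(N_i)|\le L$. For $z\ge2C_3$, take $y=\min\{z/(2C_3),y_0\}$ and combine the last bound with \eqref{eq:good} and Lemma~\ref{lem:post}(vi). Smaller $z$ are covered by increasing $C$. \qed

\section{Proof for the index policy}\label{app:index}

The proof of Proposition~\ref{prop:main}(i) uses the policy only through Proposition~\ref{prop:ceiling} and Lemma~\ref{lem:delay}. We verify both conclusions for the index policy.

\emph{The ceiling.} On $\TT_{y_0}$, take the first violation $h$, and define $i$, $\lambda$ and $g_i$ as in the proof of Proposition~\ref{prop:ceiling}. Every admissible $\sigma$ has $\E_h[(\lambda-M_i)\sigma]\ge\E_hg_i>0$, so $\Lambda_i\le\lambda$.

If a best arm has count at least $t$, Lemma~\ref{lem:post}(ii) with $r=1/(2L)$ puts its posterior mean, and hence its index, above $\lambda$. Otherwise $m\ge n/2$. Let $\sigma$ draw $t$ times from arm~1, and continue to $m$ if the average is at least $\mu(\theta_1-1/(2L))$. It continues with probability at least $1/2$ when $\xi_1\ge\theta_1$, and at most $e^{-cL^2}$ when $M_1\le\lambda$. By Lemma~\ref{lem:post}(iii) and (v),
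\[
\E_h[(M_1-\lambda)\sigma]\ge cnL^{-1}e^{-CL^{9/10}}-CL^5>0.
\]
In either case some index exceeds $\Lambda_i$, so $i$ is not pulled, a contradiction.

\emph{Neglect.} Work on $\TT_{16L}$ and put $\lambda'=\mu(\theta_1-3\eta)$. For an inferior arm with count at least $L^2$, Lemma~\ref{lem:post}(ii) gives $\E_h(\lambda'-M_i)^+>n\,\E_h(M_i-\lambda')^+$. Hence $\Lambda_i\le\lambda'$.

If $m\ge L^3/p$, let $\sigma$ run the test in \eqref{eq:retest} on arm~1 and continue to $m$ after a pass. Then
\[
\E_h[(M_1-\lambda')\sigma]\ge cm\,p_{s_1}-CL^2>0,
\]
so $\Lambda_1>\lambda'$. Inferior arms therefore receive at most $K(L^2+1)+L^3/p$ pulls in total. Since $\PP_\theta(\TT_{16L}^c)\le n^{-2}$, the conclusion of Lemma~\ref{lem:delay} holds. \qed

\end{document}
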